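\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[textwidth=15cm,textheight=22.5cm,hmarginratio=1:1,vmarginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\dbar}{\bar\partial}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N_+}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\bk}{\mathbf k}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Bulk and edge universality for polyanalytic kernels]
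{Bulk and edge universality for polyanalytic correlation kernels of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K_{q,mQ,n}$ be the reproducing kernel of the span of the monomials
$\bar z^rz^j$, $r<q$, $j<n$, in $L^2(e^{-mQ})$. Haimi proved that for $q=2$ and
real-analytic $Q$, its scaling limit in the bulk of the droplet is a Laguerre kernel.
We prove this for every $C^2$-smooth weight and every order $q$, uniformly in the range
$q=\mathrm o(m)$, which cannot be enlarged. When $q\to\infty$, the limit is a Bessel
kernel. For fixed $q$ and $Q\in C^{2,\alpha}$, the error is $\mathrm O(m^{-\alpha/2})$.
We also prove boundary universality for every fixed $q$ and every $C^2$-smooth weight.
Whenever the rescaled droplet converges in measure to a half-plane or a strip, the kernel
converges to an explicit limit built from Hermite functions. For $q=1$, this removes the
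analyticity assumptions from the soft edge theorems of Hedenmalm--Wennman and
Cronvall--Wennman, and it gives the limit at cusps and double points conjectured by
Ameur, Kang, Makarov and Wennman.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}
Area is measured by $\mathrm dA=\pi^{-1}\mathrm dx\,\mathrm dy$, and
$\Delta=\partial\dbar$. The open disk of radius $r$ about $a$ is $\D(a,r)$, and $1_E$ is
the indicator of a set $E$. The norm and the inner product of $L^2(e^{-\varphi}\mathrm dA)$
are written $\|\cdot\|_\varphi$ and $\langle\cdot,\cdot\rangle_\varphi$. The Laguerre
polynomials $L_r$ are orthonormal for $e^{-t}\mathrm dt$ on $(0,\infty)$ and satisfy
$L_r(0)=1$. We abbreviate
\[
\Lambda:=L^1_{q-1}=L_0+\dots+L_{q-1}.
\]
We fix a smooth function $\chi_0:[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac12]$ and
is supported in $[0,1)$.

\subsection{Spaces of polyanalytic polynomials}
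Throughout the paper, the weight $Q:\C\to\R$ is $C^2$-smooth and satisfies
$Q(z)\ge(1+\epsilon_0)\log|z|^2$ for some $\epsilon_0>0$ and all large $|z|$. Solutions of
$\dbar^qf=0$ are called \emph{$q$-analytic}. They are the sums $\sum_{r<q}\bar z^rf_r$ with
analytic $f_r$. For $m>0$ and positive integers $q,n$, put
\[
\Pol_{q,n}:=\operatorname{span}\{\bar z^rz^j:0\le r<q,\ 0\le j<n\},\qquad
A^2_{q,mQ,n}:=\Pol_{q,n}\cap L^2(e^{-mQ}).
\]
Our subject is the reproducing kernel $K_{q,mQ,n}$ of $A^2_{q,mQ,n}$.

\subsection{Determinantal point processes}
The function $K_{q,mQ,n}(z,w)e^{-\frac m2Q(z)-\frac m2Q(w)}$ is the correlation kernel of a
determinantal point process. For $q=1$, this process describes the eigenvalues of a random
normal matrix. For $Q=|z|^2$, it describes free fermions in the first $q$ Landau levels.

We magnify the process around a point $a$ of $\cN:=\{\Delta Q>0\}$, in a direction $\nu$
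with $|\nu|=1$. Put
\begin{equation}\label{eq:coord}
b:=m\Delta Q(a),\qquad z=a+\frac{\nu\xi}{\sqrt b},\qquad w=a+\frac{\nu\eta}{\sqrt b},
\end{equation}
and
\[
h_a(z):=\tfrac12Q(a)+\partial Q(a)(z-a)+\tfrac12\partial^2Q(a)(z-a)^2 .
\]
A correlation kernel of the magnified process is
\begin{equation}\label{eq:bk}
\bk_m(\xi,\eta):=\frac1b\,K_{q,mQ,n}(z,w)\,e^{-\frac m2Q(z)-\frac m2Q(w)}\,
e^{-\ii m\im h_a(z)+\ii m\im h_a(w)} .
\end{equation}
The last factor is unimodular and cancels in the intensity functions
$\det[\bk_m(\xi_i,\xi_j)]$. Locally uniform convergence of $\bk_m$ thus gives convergence
of all intensity functions.

\subsection{Weighted potential theory}
Let $\widehat Q$ be the largest subharmonic minorant of $Q$ that is at most
$\log|z|^2+\mathrm O(1)$ at infinity. The \emph{droplet} is the compact set
$\cS:=\{\widehat Q=Q\}$. It is known \cite{Be1,HM} that $\widehat Q$ is $C^{1,1}$-smooth and
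that
\begin{equation}\label{eq:pot}
\Delta\widehat Q=1_{\cS}\,\Delta Q\quad\text{a.e.},\qquad
\widehat Q(z)=\log|z|^2+\mathrm O(1)\quad\text{as }z\to\infty .
\end{equation}
In particular, $\widehat Q$ is harmonic off $\cS$. The \emph{bulk} is the interior of
$\cS\cap\cN$.

\subsection{Earlier work on analytic polynomials}
For $q=1$, the bulk limit of $\bk_m$ is the Ginibre kernel
\[
\mathbf G(\xi,\eta):=e^{\xi\bar\eta-\frac12|\xi|^2-\frac12|\eta|^2}.
\]
This was shown by Ameur, Hedenmalm and Makarov \cite{AHM}, and by Berman \cite{Be2}, who
needs little smoothness of $Q$.

At the boundary of the droplet, the limit involves the error function. Hedenmalm and
Wennman \cite{HW} proved this for real-analytic $Q$ along a regular analytic outer
boundary, by means of orthogonal polynomials. Cronvall and Wennman \cite{CW} found a direct
proof which allows several components. They assume that $Q$ is real-analytic and that
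$\partial\cS$ consists of finitely many real-analytic Jordan curves. Ameur \cite{Am} has
since adapted their approach to the almost Hermitian regime.

Near a cusp or a double point of $\partial\cS$, the magnified droplet can look like a strip.
Ameur, Kang, Makarov and Wennman \cite{AKMW} showed that the subsequential limits there are
non-trivial when the strip is wide enough, and they conjectured a formula for the limit.

\subsection{Earlier work on polyanalytic polynomials}
For $Q=|z|^2$, Haimi and Hedenmalm \cite{HH1} computed the bulk and boundary limits for all
fixed $q$; fluctuations in this model are treated in \cite{HaW}. For general weights, local
expansions of polyanalytic Bergman kernels were studied in \cite{HH2}. The best
universality theorem that we know of is the main result of \cite{Ha}.

\begin{thm}[Haimi]\label{thm:haimi}
Let $q=2$ and $M>0$, and let $a$ be a bulk point near which $Q$ is real-analytic. Then, as
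$m\to\infty$ with $n\ge m-M$,
\[
|\bk_m(\xi,\eta)|=|L^1_{1}(|\xi-\eta|^2)|\,e^{-\frac12|\xi-\eta|^2}+\mathrm O(m^{-1/2})
\]
uniformly on compact subsets of $\C^2$.
\end{thm}

For $q>2$, the paper \cite{Ha} outlines an argument, which depends on an estimate for
$\dbar^q$ that is not proved there. It also asks about the boundary, and about the regime
where $q$ grows together with $m$ and $n$, in which it predicts a Bessel kernel. Spectral
subspaces of magnetic Schr\"odinger operators give a different generalization of the Landau
levels; see \cite{Ko}.

\subsection{Main results}
Our first theorem concerns the bulk.

\begin{thm}\label{thm:bulk}
Let $X$ be a compact subset of the bulk. There is $\kappa>0$ such that the following
statements hold as $m\to\infty$ with $n\ge(1-\kappa)m$, uniformly for $a\in X$ and for
$(\xi,\eta)$ in compact subsets of $\C^2$.
\begin{enumerate}
\item[(i)] If $q=q(m)\ge1$ satisfies $q/m\to0$, then
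\[
\frac1q\,\bk_m(\xi,\eta)=\frac1q\,L^1_{q-1}(|\xi-\eta|^2)\,\mathbf G(\xi,\eta)+\mathrm o(1).
\]
\item[(ii)] If $q$ is fixed and $Q$ is of class $C^{2,\alpha}$ near $X$, where
$0<\alpha\le1$, then the error in \textup{(i)} is $\mathrm O(m^{-\alpha/2})$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:haimi} follows from the case $q=2$, $\alpha=1$ of (ii) by taking absolute
values. We show in Section \ref{sec:sharp} that (i) can fail as soon as $q$ is proportional
to $m$.

Since $q^{-1}L^1_{q-1}(t/q)\to J_1(2\sqrt t)/\sqrt t$ locally uniformly
\cite[Theorem 8.1.3]{Sz}, part (i) gives the Bessel kernel in a joint limit.

\begin{cor}\label{cor:bessel}
If $q\to\infty$ and $q/m\to0$ in Theorem \ref{thm:bulk}, then, locally uniformly,
\[
\frac1q\,\bk_m\Big(\frac\xi{\sqrt q},\frac\eta{\sqrt q}\Big)\longrightarrow
\frac{J_1(2|\xi-\eta|)}{|\xi-\eta|}.
\]
\end{cor}

We turn to the boundary. Let $P_0,P_1,\dots$ be the real orthonormal polynomials for
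$e^{-2s^2}\mathrm ds$ on $\R$, and let $\psi_r(s):=P_r(s)e^{-s^2}$ be the corresponding
Hermite functions. For a non-empty open interval $I\subset\R$, bounded or not, put
$\Omega_I:=\{\xi:\re\xi\in I\}$. With $\xi=x+\ii y$ and $\eta=x'+\ii y'$, define
\begin{equation}\label{eq:limit}
\bk_{q,I}(\xi,\eta):=e^{-\ii xy+\ii x'y'}\sum_{r=0}^{q-1}\int_I
\psi_r(x-t)\,\psi_r(x'-t)\,e^{2\ii t(y-y')}\dd t .
\end{equation}
For $q=1$, completing the square gives
\begin{equation}\label{eq:q1}
\bk_{1,I}(\xi,\eta)=\mathbf G(\xi,\eta)\,\frac1{\sqrt{2\pi}}\int_{2I}
e^{-\frac12(\xi+\bar\eta-t)^2}\dd t .
\end{equation}

\begin{thm}\label{thm:edge}
Fix $q\ge1$ and $M>0$, and let $m\to\infty$ with $|n-m|\le M$. In \eqref{eq:coord}, take
points $a=a_m$ converging to a point of $\cN$, and arbitrary directions $\nu=\nu_m$.
Suppose that the rescaled droplets $\cS_m:=\{\xi:z\in\cS\}$ satisfy
\begin{equation}\label{eq:hyp}
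1_{\cS_m}\to1_{\Omega_I}\quad\text{in }L^1_{\mathrm{loc}}(\C)
\end{equation}
for a non-empty open interval $I$. Then $\bk_m\to\bk_{q,I}$ uniformly on compact subsets of
$\C^2$.
\end{thm}

The hypothesis \eqref{eq:hyp} is local. Nothing is assumed about the topology of $\cS$, or
about its regularity or the positivity of $\Delta Q$ elsewhere. Here are the two main
applications.

\begin{cor}\label{cor:edge}
Fix $q\ge1$ and $M>0$, let $p\in\partial\cS\cap\cN$, and let $m\to\infty$ with $|n-m|\le M$.
\begin{enumerate}
\item[(a)] Suppose that near $p$, the droplet is one of the two sides of a $C^1$ arc. Take
$a=p$, and let $\nu$ be the outer unit normal. Then $\bk_m\to\bk_{q,(-\infty,0)}$ locally
uniformly. In particular,
\[
\bk_m(\xi,\xi)\to\sum_{r=0}^{q-1}\int_{\re\xi}^\infty\psi_r(s)^2\dd s .
\]
\item[(b)] Suppose that, after a rigid motion, $p=0$ and the part of $\cS$ in a box
$\{|x|<d,\ 0<y<d\}$ agrees up to a null set with $\{g_-(y)\le x\le g_+(y)\}$, where
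$g_\pm\in C^1[0,d]$ and $g_\pm(0)=g_\pm'(0)=0$. Take $\nu=1$, and let $a_m\to0$ be
midpoints of horizontal cross-sections of length $(2T+\mathrm o(1))/\sqrt b$, where $T>0$.
Then $\bk_m\to\bk_{q,(-T,T)}$ locally uniformly.
\end{enumerate}
\end{cor}

Part (a) applies to inner and outer boundaries alike. For $q\ge2$, we know of no earlier
boundary limit for general weights. For $q=1$, part (a) extends the soft edge theorems of
\cite{HW,CW} from real-analytic to $C^2$-smooth weights, with no global condition on the
droplet. Part (b) covers cusps and double points. By \eqref{eq:q1}, its case $q=1$ is the
conjecture of \cite{AKMW} mentioned above, for every $T>0$, under our standing assumptions
on $Q$.

We comment on the proofs and their sources. They use neither asymptotic expansions nor
estimates for $\dbar^q$. We approximate the analytic coefficients of a polyanalytic
function one at a time, in a norm strong enough to absorb the powers of $\bar z$. This is
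done with H\"ormander's theorem, in the manner of Tian's peak sections \cite{Ti}. As in
\cite{AHM,Ha}, the weight is modified to control the degree. In the bulk, uniformity in $q$
comes from Lubinsky's comparison method \cite{Lu}.

At the boundary, we use the normal family argument of Ameur, Kang and Makarov \cite{AKM}.
The idea of confining the limit functions by the Bernstein--Walsh inequality and the
Paley--Wiener theorem is due to Cronvall and Wennman \cite{CW}, and we extend it to
polyanalytic functions. For the converse step, they build trial kernels from polynomials
that peak along curves near the analytic boundary. We show instead that one application of
H\"ormander's theorem suffices, if the weight is $m\widehat Q$ minus the potential of a
microscopic piece of the droplet (Lemma \ref{lem:lower}). This is what makes all regularity
of $\partial\cS$ unnecessary.

\subsection{Further questions}
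Theorem \ref{thm:edge} is proved for fixed $q$ and gives no rate of convergence. We do not
know how fast $q$ may grow at the boundary. We also leave open the bulk limit when $q/m$
tends to a positive number.

\section{Some estimates for polyanalytic functions}\label{sec:local}

With the coordinates \eqref{eq:coord}, put
\[
\varphi(\xi):=mQ(z)-2m\re h_a(z),\qquad
\mathcal Tf(\xi):=b^{-1/2}f(z)e^{-mh_a(z)} .
\]
The map $\mathcal T$ is an isometry of $L^2(e^{-mQ})$ onto $L^2(e^{-\varphi})$. The space
$\cH:=\mathcal TA^2_{q,mQ,n}$ consists of $q$-analytic functions. Its reproducing kernel is
\[
\cK(\xi,\eta)=b^{-1}K_{q,mQ,n}(z,w)e^{-mh_a(z)-m\overline{h_a(w)}},
\]
and we have
\begin{equation}\label{eq:bkK}
\bk_m(\xi,\eta)=\cK(\xi,\eta)e^{-\frac12\varphi(\xi)-\frac12\varphi(\eta)} .
\end{equation}
Let $a$ range over a compact subset of $\cN$, and let $\omega$ be a modulus of continuity
for the second derivatives of $Q$ on a neighborhood of that set. By Taylor's formula,
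\begin{equation}\label{eq:taylor}
\big|\varphi(\xi)-|\xi|^2\big|\le C\,\omega\big(|\xi|/\sqrt b\big)\,|\xi|^2
\end{equation}
as long as $|\xi|/\sqrt b$ is below a fixed positive number.

For fixed $q$, we will use the following \emph{interior estimate}, which holds because
$\dbar^q$ is elliptic. On a compact subset of a disk $D$, any given derivative of a
$q$-analytic function $F$ is bounded by $C(\int_D|F|^2\dA)^{1/2}$. In particular, a family
of $q$-analytic functions that is bounded in $L^2_{\mathrm{loc}}$ is normal.

For growing $q$ we need explicit constants. Note first that $\Lambda(0)=q$ and
$\int_0^\infty\Lambda^2e^{-t}\dd t=q$. From
$L_r(t)=\sum_j\binom rj(-t)^j/j!$ and $\binom rj\le r^j/j!$ we get, for $t,s\ge0$,
\begin{equation}\label{eq:lag1}
|L_r(t)|\le e^{2\sqrt{rt}},\qquad |\Lambda(t)|\le qe^{2\sqrt{qt}},\qquad
|\Lambda(ts)|\le qe^{2\sqrt{qt}}(1+s)^{q-1}.
\end{equation}
We also have $|L_r(t)|\le e^{t/2}$ for $t\ge0$ \cite[(7.21.3)]{Sz}, and
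$\frac{\mathrm d}{\mathrm d\lambda}[\lambda\Lambda(\lambda t)]=qL_{q-1}(\lambda t)$. Hence
\begin{equation}\label{eq:lag2}
|\Lambda(t)|\le qe^{t/2},\qquad
|\lambda\Lambda(\lambda t)-\Lambda(t)|\le q\,|\lambda-1|\,e^{t}
\qquad(t\ge0,\ 0<\lambda\le2).
\end{equation}

\begin{lem}\label{lem:repro}
Let $F$ be $q$-analytic in $\C$, and let $1\le\lambda\le2$, $\tau\ge256q$ and
$D=\D(\xi_0,\sqrt\tau)$. Then
\begin{equation}\label{eq:point}
|F(\xi_0)|^2e^{-\lambda|\xi_0|^2}\le4q\int_D|F|^2e^{-\lambda|\xi|^2}\dA .
\end{equation}
If $\xi_0=0$, then also
\begin{equation}\label{eq:repro}
\Big|F(0)-\int_DF(\xi)\,\lambda\Lambda(\lambda|\xi|^2)\,e^{-\lambda|\xi|^2}\dA\Big|
\le5e^{-\tau/2}\Big(\int_D|F|^2e^{-\lambda|\xi|^2}\dA\Big)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $\xi_0=0$ and $\lambda=1$. Write $F=\sum_{r<q}\bar\xi^rF_r$. The mean of
$F$ over the circle $|\xi|^2=t$ is $Y(t)=\sum_{r<q}F_r^{(r)}(0)t^r/r!$, a polynomial of
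degree less than $q$ with $Y(0)=F(0)$. Put
\[
N^2:=\int_0^\infty|Y|^2e^{-t}\dd t,\qquad
N_\tau^2:=\int_0^\tau|Y|^2e^{-t}\dd t\le\int_D|F|^2e^{-|\xi|^2}\dA .
\]
Expanding $Y$ in $L_0,\dots,L_{q-1}$ shows that
\[
Y(0)=\int_0^\infty Y\Lambda e^{-t}\dd t,\qquad |Y(t)|\le N\sqrt q\,e^{2\sqrt{qt}} .
\]
For $t\ge\tau$ we have $2\sqrt{qt}\le t/8$ and $q\le e^{t/256}$. Therefore
$|Y(t)|^2\le N^2e^{t/2}$ and $|Y(t)\Lambda(t)|\le Ne^{t/2}$ for such $t$. The first bound
gives $N^2-N_\tau^2\le2e^{-\tau/2}N^2$, so $N^2\le2N_\tau^2$. It follows that
\[
|F(0)|^2\le2qN_\tau^2,\qquad
\Big|F(0)-\int_0^\tau Y\Lambda e^{-t}\dd t\Big|\le2e^{-\tau/2}N\le3e^{-\tau/2}N_\tau .
\]
The last integral is the one in \eqref{eq:repro}.

The substitution $\xi\mapsto\xi/\sqrt\lambda$ gives both claims for general $\lambda$. To
get \eqref{eq:point} for general $\xi_0$, apply it at the origin to
$F(\xi_0+\xi)e^{-\lambda\xi\bar\xi_0-\lambda|\xi_0|^2/2}$.
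\end{proof}

\section{H\"ormander-type approximation by polynomials}\label{sec:horm}

We use H\"ormander's theorem in the following form \cite[Theorem 4.4.2]{Ho}. If $\Psi$ is
subharmonic in $\C$ and $f\in L^2(e^{-\Psi})$, then the equation $\dbar v=f$ has a solution
with
\[
\int_\C|v|^2e^{-\Psi}(1+|z|^2)^{-2}\dA\le\int_\C|f|^2e^{-\Psi}\dA .
\]

\begin{lem}\label{lem:horm}
Let $\sigma\ge0$ be a bounded measurable function with compact support, and put
\[
s:=\int\sigma\dA,\qquad V(z):=\int\log|z-w|^2\sigma(w)\dA(w).
\]
Let $\Phi$ be a continuous function on $\C$ such that $\Delta\Phi\ge\sigma$ as distributions
and $\Phi=m\log|z|^2+\mathrm O(1)$ at infinity. Then for each $g\in C_c^\infty(\C)$ there is
an analytic polynomial $p$ of degree less than $m-s+1$ such that
\[
\int_\C|g-p|^2e^{V-\Phi}(1+|z|^2)^{-2}\dA\le\int_\C|\dbar g|^2e^{V-\Phi}\dA .
\]
\end{lem}

\begin{proof}
The function $\Psi=\Phi-V$ is subharmonic. Solve $\dbar v=\dbar g$ as above. Then $p:=g-v$
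is entire and satisfies the inequality. Since $V=s\log|z|^2+\mathrm O(1)$ at infinity, we
have $\int|p|^2(1+|z|^2)^{s-m-2}\dA<\infty$. This forces the coefficient of $z^j$ in $p$ to
vanish for $j\ge m-s+1$.
\end{proof}

At the boundary, we will apply the lemma with bounded mass $s$. In the bulk, we take $s$
proportional to $m$.

\begin{prop}\label{prop:peak}
Let $X$ be a compact subset of the bulk. There are positive constants $\delta,\kappa,c,m_0$
with the following property. Let $a\in X$, $m\ge m_0$, $q\le\kappa m$, $n\ge(1-\kappa)m$ and
$\frac12\le\mu\le1$, and put $\chi(\xi):=\chi_0(|\xi|/(\delta\sqrt b))$. Then
$\varphi(\xi)\ge\frac12|\xi|^2$ on the support of $\chi$, and there is $F_\mu\in\cH$ with
\[
\big\|F_\mu-\chi\,\Lambda(\mu|\xi|^2)\big\|_\varphi\le e^{-cm}.
\]
\end{prop}

\begin{proof}
Choose positive $\delta,\beta,B$ such that for every $a\in X$, the disk $\D(a,\delta)$ lies
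in $\cS$, and on this disk
\[
\beta\le\Delta Q\le B,\qquad Q(z)-2\re h_a(z)\ge\tfrac12\Delta Q(a)|z-a|^2 .
\]
The second inequality is the claim about $\varphi$. After a translation, $a=0$.

Let $4\kappa\le\beta\delta^2$. We apply Lemma \ref{lem:horm} with
\[
\Phi=m\widehat Q,\qquad s=4\kappa m,\qquad \sigma=s\delta^{-2}1_{\D(0,\delta)},\qquad
g(z)=\chi_0(|z|/\delta)e^{mh_a(z)} .
\]
The condition $\Delta\Phi\ge\sigma$ follows from \eqref{eq:pot}. We have
$|V(z)-s\log(1+|z|^2)|\le C_1s$ in $\C$, with $C_1$ depending only on $\delta$. On the
support of $\dbar g$, we have $\widehat Q=Q$ and
$|e^{mh_a}|^2e^{-mQ}\le e^{-m\beta\delta^2/8}$. Since $\widehat Q\le Q$ everywhere, we
obtain a polynomial $p$ of degree less than $(1-4\kappa)m+1$ with
\[
\int_\C|g-p|^2(1+|z|^2)^{s-2}e^{-mQ}\dA\le C_2e^{-m(\beta\delta^2/8-C_3\kappa)} .
\]
The constants $C_2$ and $C_3$ depend only on $\delta$ and $\chi_0$.

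Put $f(z):=\sqrt b\,\Lambda(\mu b|z|^2)p(z)$. Its degree in $\bar z$ is less than $q$, and
its degree in $z$ is less than $(1-3\kappa)m$. Hence $f\in\Pol_{q,n}$. By \eqref{eq:lag1}
and $2q\le s$,
\[
|\Lambda(\mu b|z|^2)|^2\le q^2e^{4m\sqrt{\kappa B}}(1+|z|^2)^{s-2}.
\]
Consequently
\[
\big\|f-\sqrt b\,\Lambda(\mu b|z|^2)g\big\|_{mQ}^2
\le C_2\,b\,q^2\,e^{-m(\beta\delta^2/8-C_3\kappa-4\sqrt{\kappa B})} .
\]
If $\kappa$ is small enough, the right-hand side is at most $e^{-2cm}$ for some $c>0$ and
all large $m$. In particular $f\in A^2_{q,mQ,n}$, and we take $F_\mu:=\mathcal Tf$.
\end{proof}

\section{Local blow-up in the bulk}\label{sec:bulk}

We first treat the case $\eta=0$. Put $k:=\cK(\cdot,0)$, so that $\|k\|_\varphi^2=k(0)$.

\begin{prop}\label{prop:center}
Let $X$ and $\kappa$ be as in Proposition \ref{prop:peak}, let $n\ge(1-\kappa)m$, and fix
$R>0$. Uniformly for $a\in X$ and $|\xi|\le R$, the difference $k(\xi)-\Lambda(|\xi|^2)$ is
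$\mathrm o(q)$ under the assumption of Theorem \ref{thm:bulk}\textup{(i)}, and it is
$\mathrm O(m^{-\alpha/2})$ under the assumption of Theorem \ref{thm:bulk}\textup{(ii)}.
\end{prop}

\begin{proof}
(i) Fix $0<\epsilon<\frac12$, and put $\mu=1-\epsilon$ and $\lambda=1+\epsilon$. By
\eqref{eq:taylor}, there is $\delta_1\in(0,\delta/2)$, independent of $a$ and $m$, such that
\[
\mu|\xi|^2\le\varphi(\xi)\le\lambda|\xi|^2\quad\text{on }D:=\D(0,\sqrt\tau),
\qquad\tau:=b\delta_1^2 .
\]
Note that $\chi=1$ on $D$. For large $m$ we have $\tau\ge1024q$ and $\tau>4R^2$, because
$q/m\to0$. Let $\|\cdot\|_D$ and $\langle\cdot,\cdot\rangle_D$ refer to the measure
$1_De^{-\lambda|\xi|^2}\mathrm dA$. Then $\|\cdot\|_D\le\|\cdot\|_\varphi$. By
\eqref{eq:point}, $k(0)^2\le4q\|k\|^2_\varphi$, so $k(0)\le4q$.

For a lower bound on $k(0)$, we test with $F_\mu$. Applying \eqref{eq:point} to
$F_\mu-\Lambda(\mu|\xi|^2)$ gives $|F_\mu(0)-q|\le2\sqrt q\,e^{-cm}$. By \eqref{eq:lag1},
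$|\Lambda(\mu t)|\le qe^{t/8}$ for $t\ge\tau$. Thus
\[
\|\chi\Lambda(\mu|\xi|^2)\|_\varphi^2
\le\int_0^\tau\Lambda(\mu t)^2e^{-\mu t}\dd t+\int_\tau^\infty\Lambda(\mu t)^2e^{-t/2}\dd t
\le\frac q\mu+4q^2e^{-\tau/4}.
\]
The errors here are exponentially small in $m$, so
\begin{equation}\label{eq:lowerdiag}
k(0)\ge\frac{|F_\mu(0)|^2}{\|F_\mu\|_\varphi^2}\ge\mu q-\mathrm o(1).
\end{equation}

Now put $\ell(\xi):=\lambda\Lambda(\lambda|\xi|^2)$. We have $\|\ell\|_D^2\le\lambda q$ and
$\|k\|_D^2\le k(0)$. Moreover, $\langle k,\ell\rangle_D=k(0)+\mathrm o(1)$ by
\eqref{eq:repro}. Together with \eqref{eq:lowerdiag}, this gives
\[
\|k-\ell\|_D^2\le\lambda q-k(0)+\mathrm o(1)\le2\epsilon q+\mathrm o(1).
\]
For $|\xi|\le R$, the disk $\D(\xi,\frac12\sqrt\tau)$ lies in $D$. We apply
\eqref{eq:point} to $k-\ell$ on this disk, and compare $\ell$ with $\Lambda$ by
\eqref{eq:lag2}. The result is
\[
q^{-1}|k(\xi)-\Lambda(|\xi|^2)|\le\big(\sqrt{8\epsilon}+\epsilon\big)e^{R^2}+\mathrm o(1).
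\]
As $\epsilon$ is arbitrary, the first claim follows.

(ii) This time let $\tau=(\log m)^2$ and $D=\D(0,\sqrt\tau)$. For large $m$,
\eqref{eq:taylor} gives
\begin{equation}\label{eq:holder}
\big|\varphi(\xi)-|\xi|^2\big|\le Cm^{-\alpha/2}|\xi|^{2+\alpha}\le1,\qquad\xi\in D .
\end{equation}
Since $q$ is fixed, $\int_\tau^\infty\Lambda^2e^{-t/2}\dd t=\mathrm O(m^{-2})$. So by
Proposition \ref{prop:peak} with $\mu=1$,
\begin{equation}\label{eq:F1}
\|F_1-1_D\Lambda(|\xi|^2)\|_\varphi=\mathrm O(m^{-1}).
\end{equation}
Let $G\in\cH$ with $\|G\|_\varphi\le1$. By \eqref{eq:holder},
\[
|e^{-\varphi}-e^{-|\xi|^2}|\le Cm^{-\alpha/2}|\xi|^{2+\alpha}e^{-\varphi/2}e^{-|\xi|^2/2}
\quad\text{on }D.
\]
We use \eqref{eq:F1}, then this bound with the Cauchy--Schwarz inequality, and finally
\eqref{eq:repro} with $\lambda=1$:
\begin{align*}
\langle G,F_1\rangle_\varphi
&=\int_DG\,\Lambda(|\xi|^2)e^{-\varphi}\dA+\mathrm O(m^{-1})\\
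&=\int_DG\,\Lambda(|\xi|^2)e^{-|\xi|^2}\dA+\mathrm O(m^{-\alpha/2})
=G(0)+\mathrm O(m^{-\alpha/2}).
\end{align*}
Since $G(0)=\langle G,k\rangle_\varphi$ and $F_1-k\in\cH$, this means that
$\|F_1-k\|_\varphi=\mathrm O(m^{-\alpha/2})$. By \eqref{eq:F1}, we get
$\|k-1_D\Lambda(|\xi|^2)\|_\varphi=\mathrm O(m^{-\alpha/2})$. The interior estimate turns
this into the asserted pointwise bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bulk}]
We apply Proposition \ref{prop:center} to a small compact neighborhood of $X$, with center
$w$ in place of $a$. Put $\lambda:=\Delta Q(w)/\Delta Q(a)$. For bounded $\xi$ and $\eta$,
we get
\begin{equation}\label{eq:recenter}
b^{-1}K_{q,mQ,n}(z,w)=\big[\lambda\Lambda(\lambda|\xi-\eta|^2)+\mathcal E\big]\,
e^{m(h_w(z)+\frac12Q(w))},
\end{equation}
where $\mathcal E$ is $\mathrm o(q)$ in case (i) and $\mathrm O(m^{-\alpha/2})$ in case
(ii). Let $\omega_m:=\omega(Cm^{-1/2})$ with a large constant $C$. Then
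$\lambda=1+\mathrm O(\omega_m)$.

The expression
\[
h_w(z)+\tfrac12Q(w)=Q(w)+\partial Q(w)(z-w)+\tfrac12\partial^2Q(w)(z-w)^2
\]
is linear in $Q$. Write $Q=2\re h_a+\Delta Q(a)|\cdot-a|^2+E$. The first summand contributes
$h_a(z)+\overline{h_a(w)}$, and the second contributes
$\Delta Q(a)(z-a)\overline{(w-a)}=\xi\bar\eta/m$. The third contributes
$\mathrm O(\omega_m/m)$, because $E$ vanishes at $a$ with its derivatives of order at most
two. By \eqref{eq:recenter} and \eqref{eq:lag2},
\[
\cK(\xi,\eta)=\Lambda(|\xi-\eta|^2)e^{\xi\bar\eta}+\mathrm O(|\mathcal E|+q\omega_m).
\]
We have $\omega_m\to0$, and $\omega_m=\mathrm O(m^{-\alpha/2})$ in case (ii). The theorem
follows from \eqref{eq:bkK}, \eqref{eq:taylor} and \eqref{eq:lag2}.
\end{proof}

\section{The limiting spaces at the boundary}\label{sec:model}

In this section and the next, $q$ is fixed and $\xi=x+\ii y$. Let $\cF_q$ be the space of
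$q$-analytic functions in $L^2(e^{-|\xi|^2})$. For $c=(c_0,\dots,c_{q-1})\in L^2(\R)^q$, put
\begin{equation}\label{eq:Fc}
F^c(\xi):=e^{-\xi^2/2}\int_\R g(t,x)\,e^{2t\xi-t^2}\dd t,\qquad
g(t,x):=\sum_{r<q}c_r(t)P_r(x-t).
\end{equation}
Equivalently,
\begin{equation}\label{eq:Fc2}
F^c(\xi)e^{-|\xi|^2/2}=e^{-\ii xy}\sum_{r<q}\int_\R c_r(t)\psi_r(x-t)e^{2\ii ty}\dd t .
\end{equation}
The next lemma is the well-known decomposition into Landau levels (compare \cite{Va}). We
include the proof to fix the normalizations.

\begin{lem}\label{lem:landau}
The map $c\mapsto F^c$ is unitary from $L^2(\R)^q$ onto $\cF_q$.
\end{lem}

\begin{proof}
The function $F^c$ is a polynomial of degree less than $q$ in $x=\frac12(\xi+\bar\xi)$ with
entire coefficients, so it is $q$-analytic. The map is isometric by \eqref{eq:Fc2},
Plancherel's theorem in $y$, and the orthonormality of the $\psi_r$.

Let $F\in\cF_q$. Then $G:=Fe^{\xi^2/2}$ belongs to $L^2(e^{-2x^2})$. Hence
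$G(x+\ii y)=\int\gamma(t,x)e^{2\ii ty}\dd t$ in the $L^2$ sense, with
$\gamma\in L^2(e^{-2x^2}\mathrm dt\,\mathrm dx)$. The equation $\dbar^qG=0$ becomes
$(\partial_x-2t)^q\gamma=0$. So for almost every $t$, the function
$g(t,x):=\gamma(t,x)e^{t^2-2tx}$ is a polynomial in $x$ of degree less than $q$. Expand it
as in \eqref{eq:Fc}. Then
$\sum_r\int|c_r|^2\dd t=\iint|\gamma|^2e^{-2x^2}\dd t\dd x<\infty$, and $F=F^c$.
\end{proof}

Let $\cF_{q,I}$ be the closed subspace of those $F^c$ for which $c$ vanishes off $I$. By
\eqref{eq:limit} and \eqref{eq:Fc2}, its reproducing kernel is
\[
\cK_{q,I}(\xi,\eta):=\bk_{q,I}(\xi,\eta)\,e^{\frac12|\xi|^2+\frac12|\eta|^2}.
\]
We describe this subspace by growth conditions, in terms of the function
\[
U(\xi):=2\dist(x,I)^2 .
\]
Note that $U$ is $C^{1,1}$-smooth and that $\Delta U=1_{\C\setminus\Omega_I}$ a.e.

\begin{lem}\label{lem:PW}
\textup{(a)} If $F\in\cF_q$ and $|F|^2e^{-|\xi|^2}\le C(1+|\xi|)^Ne^{-U}$ for some $C$ and
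$N\ge0$, then $F\in\cF_{q,I}$.

\textup{(b)} If $c\in C_c^\infty(I)^q$, then $F^c=\sum_{r<q}\bar\xi^rF_r$, where the $F_r$
are entire and satisfy $|F_r|^2e^{-|\xi|^2}\le C_N(1+|\xi|)^{-N}e^{-U}$ for every $N$.
\end{lem}

\begin{proof}
For $\theta\in C_c^\infty(\R)$ and every $N$, integration by parts gives
\begin{equation}\label{eq:PW}
\Big|\int\theta(t)e^{2t\xi}\dd t\Big|\le C_N(1+|\xi|)^{-N}
\max_{t\in\operatorname{supp}\theta}e^{2tx}.
\end{equation}
We also use the identity $|F|^2e^{-|\xi|^2}=|Fe^{\xi^2/2}|^2e^{-2x^2}$.

(b) Substitute $x=\frac12(\xi+\bar\xi)$ in \eqref{eq:Fc}. Each $F_re^{\xi^2/2}$ is then a
finite sum of terms $\xi^j\int\theta(t)e^{2t\xi}\dd t$ with $\theta\in C_c^\infty(I)$. For
$t\in I$ we have $4tx-2x^2=2t^2-2(x-t)^2\le2t^2-U(\xi)$. The claim follows from
\eqref{eq:PW}.

(a) Write $F=F^c$ and $G=Fe^{\xi^2/2}$, and suppose that $t_+:=\sup I$ is finite. The
hypothesis gives
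\[
|G(\xi)|\le C(1+|\xi|)^{N}e^{2t_+x},\qquad x\ge t_+ .
\]
Let $\theta\in C_c^\infty(\R)$ be supported in $[t_++d,\infty)$ for some $d>0$. The function
$\Pi(x):=\int g(t,x)\theta(t)\dd t$ is a polynomial. By Parseval's formula,
\[
\Pi(x)=\frac1\pi\int_\R G(x+\ii y)\Big(\int\theta(t)e^{t^2}e^{-2t(x+\ii y)}\dd t\Big)\dd y .
\]
For $x\ge0$, the inner integral is $\mathrm O((1+|\xi|)^{-N-2}e^{-2(t_++d)x})$ by
\eqref{eq:PW}. Hence $\Pi(x)=\mathrm O(e^{-2dx})$ as $x\to+\infty$, and so $\Pi=0$. Since
$\theta$ is arbitrary, the polynomial $g(t,\cdot)$ vanishes for almost every $t>t_+$. This
means that $c=0$ on $(t_+,\infty)$. A finite left endpoint is treated in the same way, with
$x\to-\infty$.
\end{proof}

\section{Local blow-up at the boundary}\label{sec:edge}

We assume the hypotheses of Theorem \ref{thm:edge}, and write $\varphi_m$, $\cH_m$, $\cK_m$
for the objects of Section \ref{sec:local}. The number $b$ is comparable to $m$, and
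$\varphi_m\to|\xi|^2$ locally uniformly by \eqref{eq:taylor}. With $z$ as in
\eqref{eq:coord}, put
\begin{gather*}
\Phi_m(\xi):=m\widehat Q(z),\qquad u_m(\xi):=m(Q-\widehat Q)(z),\\
\rho_m(\xi):=\frac{\Delta Q(z)}{\Delta Q(a_m)},\qquad e_m(\xi):=e^{mh_{a_m}(z)} .
\end{gather*}
Then $\rho_m\to1$ locally uniformly, $u_m\ge0$, and $\cS_m=\{u_m=0\}$. Moreover,
\begin{equation}\label{eq:rel}
\Delta\Phi_m=\rho_m1_{\cS_m}\ge0,\qquad\Delta u_m=\rho_m1_{\C\setminus\cS_m},\qquad
|e_m|^2e^{-\Phi_m}=e^{-\varphi_m+u_m}.
\end{equation}
Since $\Pol_{q,n}$ is invariant under the affine change of variable, $\cH_m$ consists of
the functions $P/e_m$, $P\in\Pol_{q,n}$, that lie in $L^2(e^{-\varphi_m})$.

The first lemma uses standard arguments from the theory of the obstacle problem; see
\cite{Ca}.

\begin{lem}\label{lem:obstacle}
We have $u_m\to U$ locally uniformly. Every compact subset of $\Omega_I$ is contained in
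$\cS_m$ for large $m$.
\end{lem}

\begin{proof}
Let $D$ be an open disk which contains a closed disk $D'\subset\Omega_I$. By \eqref{eq:hyp}
and \eqref{eq:rel}, the functions $\Delta(u_m-U)$ are uniformly bounded on $D$ and tend to
zero in $L^1(D)$. So they tend to zero in $L^2(D)$, and
\[
v_m(\xi):=\int_D\log|\xi-\eta|^2\,\Delta(u_m-U)(\eta)\dA(\eta)
\]
tends to zero uniformly on $D$. The functions $H_m:=u_m-U-v_m$ are harmonic in $D$ and
uniformly bounded below. On $D'\cap\cS_m$ we have $H_m=-v_m$, and the area of
$D'\setminus\cS_m$ tends to zero. By Harnack's inequality, the $H_m$ are locally uniformly
bounded in $D$. Every subsequential limit is harmonic and vanishes on $D'$, so it is zero.
This proves the first claim.

Let $E\subset\Omega_I$ be compact, and choose $r>0$ such that the closed $r$-neighborhood
$E'$ of $E$ lies in $\Omega_I$. For large $m$, we have $\rho_m\ge\frac12$ and
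$u_m<\frac12r^2$ on $E'$. Suppose that $\xi_0\in E\setminus\cS_m$. The function
$u_m-\frac12|\xi-\xi_0|^2$ is subharmonic in $\D(\xi_0,r)\setminus\cS_m$ and positive at
$\xi_0$. But it is non-positive on the boundary of this set, which contradicts the maximum
principle.
\end{proof}

The next two lemmas show that limits of elements of $\cH_m$ belong to $\cF_{q,I}$, and that
a dense subset of $\cF_{q,I}$ can be approximated from $\cH_m$.

\begin{lem}\label{lem:upper}
Let $G_m\in\cH_m$ have bounded norms. Then every subsequence of $(G_m)$ has a further
subsequence which converges locally uniformly to an element of $\cF_{q,I}$.
\end{lem}

\begin{proof}
By the interior estimate and Fatou's lemma, we may assume that $G_m\to G\in\cF_q$ locally
uniformly. We verify the growth condition of Lemma \ref{lem:PW}(a). The constants below do
not depend on $m$.

Write $G_m=\mathcal Tf$, where $\|f\|_{mQ}\le C$. Uniformly for $w\in\cS$ and $|\zeta|\le1$,
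\[
mQ(w+\zeta/\sqrt m)=mQ(w)+2\re\big(\sqrt m\,\partial Q(w)\zeta\big)+\mathrm O(1).
\]
The interior estimate for the $q$-analytic function
$\zeta\mapsto f(w+\zeta/\sqrt m)e^{-\sqrt m\,\partial Q(w)\zeta}$ therefore gives
\[
|\dbar^jf(w)|^2e^{-mQ(w)}\le Cm^{j+1},\qquad w\in\cS,\quad 0\le j<q .
\]
Put $P(\xi):=G_m(\xi)e_m(\xi)=b^{-1/2}f(z)$. The last bound says that
$|\dbar^jP|^2e^{-\Phi_m}\le C$ on $\cS_m$. We have $P=\sum_{r<q}\bar\xi^rp_r$, where
\[
p_r=\frac1{r!}\sum_{j=0}^{q-1-r}\frac{(-\bar\xi)^j}{j!}\,\dbar^{r+j}P
\]
is an analytic polynomial of degree less than $n$. With $N:=q-1+M$, it follows that
\begin{equation}\label{eq:BW}
|p_r|^2e^{-\Phi_m}\le C(1+|\xi|)^{2N}
\end{equation}
on $\cS_m$.

We claim that \eqref{eq:BW} holds in all of $\C$, with a larger constant. By Lemma
\ref{lem:obstacle}, a fixed disk $\D(\xi_*,r_*)$ lies in $\cS_m$ for large $m$. Consider
\[
\log|p_r|^2-\Phi_m-N\log|\xi-\xi_*|^2 .
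\]
This function is subharmonic in $\C\setminus\cS_m$. It is bounded above near infinity,
because $n-1\le m+N$, and so it extends subharmonically across $\infty$. On
$\partial\cS_m$ we have $|\xi-\xi_*|\ge r_*$, so \eqref{eq:BW} bounds the function there by
a constant independent of $m$. The maximum principle gives the claim.

By \eqref{eq:rel}, we now have
\[
|G_m|^2e^{-\varphi_m}=|P|^2e^{-\Phi_m}e^{-u_m}\le C(1+|\xi|)^{2N+2q-2}e^{-u_m}
\quad\text{in }\C .
\]
Let $m\to\infty$, and apply Lemmas \ref{lem:obstacle} and \ref{lem:PW}(a).
\end{proof}

\begin{lem}\label{lem:lower}
Let $F=F^c$ with $c\in C_c^\infty(I)^q$, and put $\chi_R(\xi):=\chi_0(|\xi|/R)$ for $R\ge1$.
For large $m$ there are $G_{m,R}\in\cH_m$ such that
\[
\lim_{R\to\infty}\ \limsup_{m\to\infty}\ \|G_{m,R}-\chi_RF\|_{\varphi_m}=0 .
\]
\end{lem}

\begin{proof}
Put $s:=M+q+1$. Since $\Omega_I$ has infinite area, it contains a compact set $E$ with
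$\int_E\mathrm dA=2s$. Let $\sigma:=\frac121_E$. By Lemma \ref{lem:obstacle} and
\eqref{eq:rel}, we have $\Delta\Phi_m\ge\sigma$ in $\C$ for large $m$. The potential $V$ of
$\sigma$ depends neither on $m$ nor on $R$, and $e^V$ is comparable to $(1+|\xi|^2)^s$ in
$\C$.

Write $F=\sum_{r<q}\bar\xi^rF_r$. We apply Lemma \ref{lem:horm} in the variable $\xi$, with
$\Phi=\Phi_m$ and $g=\chi_RF_re_m$. It yields polynomials $p_r$ of degree less than
$m-s+1\le n$. By \eqref{eq:rel}, they satisfy
\begin{multline*}
\int_\C\Big|\chi_RF_r-\frac{p_r}{e_m}\Big|^2(1+|\xi|^2)^{s-2}e^{-\varphi_m+u_m}\dA\\
\le C\int_\C|\dbar\chi_R|^2|F_r|^2(1+|\xi|^2)^se^{-\varphi_m+u_m}\dA,
\end{multline*}
where $C$ is independent of $m$ and $R$. For fixed $R$, the integral on the right is over a
fixed compact set. By Lemma \ref{lem:obstacle}, it converges as $m\to\infty$ to
\[
\int_{R/2\le|\xi|\le R}|\dbar\chi_R|^2|F_r|^2(1+|\xi|^2)^se^{-|\xi|^2+U}\dA .
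\]
By Lemma \ref{lem:PW}(b), this tends to zero as $R\to\infty$.

Since $u_m\ge0$ and $s-2\ge r$, the left-hand side dominates
$\|\bar\xi^r(\chi_RF_r-p_r/e_m)\|^2_{\varphi_m}$. Hence
$G_{m,R}:=\sum_{r<q}\bar\xi^rp_r/e_m$ belongs to $\cH_m$ and has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Let $\eta_m\to\eta$ be any convergent sequence, and put $k_m:=\cK_m(\cdot,\eta_m)$. By the
interior estimate,
\[
\|k_m\|_{\varphi_m}^2=k_m(\eta_m)\le C\|k_m\|_{\varphi_m},
\]
so these norms are bounded. By Lemma \ref{lem:upper}, every subsequence has a further
subsequence along which $k_m\to k\in\cF_{q,I}$ locally uniformly. We identify $k$.

Take $F$ and $G_{m,R}$ as in Lemma \ref{lem:lower}, with $R>2|\eta|+4$. Put
$\epsilon_{m,R}:=\|G_{m,R}-\chi_RF\|_{\varphi_m}$. Since $\chi_R=1$ on $\D(\eta,2)$, the
interior estimate gives $|G_{m,R}(\eta_m)-F(\eta_m)|\le C\epsilon_{m,R}$. Also
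$G_{m,R}(\eta_m)=\langle G_{m,R},k_m\rangle_{\varphi_m}$. Hence
\[
\big|F(\eta_m)-\langle\chi_RF,k_m\rangle_{\varphi_m}\big|\le C\epsilon_{m,R},
\]
with $C$ independent of $m$ and $R$. Letting first $m\to\infty$ and then $R\to\infty$, we
obtain
\[
F(\eta)=\int_\C F\,\bar k\,e^{-|\xi|^2}\dA .
\]
These functions $F$ are dense in $\cF_{q,I}$ by Lemma \ref{lem:landau}. Therefore
$k=\cK_{q,I}(\cdot,\eta)$.

The limit does not depend on the subsequence, and the sequence $(\eta_m)$ was arbitrary. So
$\cK_m\to\cK_{q,I}$ locally uniformly in $\C^2$. The theorem follows from \eqref{eq:bkK}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:edge}]
In (a), the arc has a tangent at $p$, so \eqref{eq:hyp} holds with $I=(-\infty,0)$.

In (b), put $y_m:=\im a_m$. The length of the cross-section is $\mathrm o(y_m)$, so
$y_m\sqrt m\to\infty$. On an interval of length $\mathrm O(m^{-1/2})$ about $y_m$, the
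functions $g_\pm$ vary by $\mathrm o(m^{-1/2})$, because $g_\pm'(y)\to0$ as $y\to0$. Thus
\eqref{eq:hyp} holds with $I=(-T,T)$.
\end{proof}

The conjecture in \cite{AKMW} is phrased with a slightly different center. There, $a_m$ is
a point of the droplet at distance $T/\sqrt{m\Delta Q(p)}$ from the boundary which is
nearest to $p$. This choice also gives $I=(-T,T)$. Indeed, the argument for (b) shows that
every subsequence has a further subsequence for which \eqref{eq:hyp} holds with some
$I\supset(-T,T)$ having $T$ or $-T$ as an endpoint. If $I$ were larger than $(-T,T)$, there
would be points near $\xi=-\ii$ at the prescribed distance from the boundary. They would be
nearer to $p$ than $a_m$ is.

\section{Remarks on the range of $q$}\label{sec:sharp}

We finish by showing that the condition $q/m\to0$ in Theorem \ref{thm:bulk} cannot be
weakened. The weight $Q(z)=2\log(1+|z|^2)$ is real-analytic, its droplet is the closed unit
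disk, and $\Delta Q(0)=2$.

\begin{prop}
For this weight, with $a=0$ and $1\le q\le n=m$, we have
\[
\frac1q\,\bk_m(0,0)=1-\frac q{2m}.
\]
\end{prop}

\begin{proof}
By rotation invariance, $K_{q,mQ,n}(\cdot,0)$ is radial, so it is a polynomial in $t=|z|^2$
of degree less than $q$. Hence $K_{q,mQ,n}(0,0)=\sum_{r<q}\pi_r(0)^2$, where the $\pi_r$
are the real orthonormal polynomials for $W(t)=(1+t)^{-2m}$ on $(0,\infty)$. We integrate
$(\pi_r^2W)'$ and $(t\pi_r^2W)'$ over $(0,\infty)$. There are no boundary terms at
infinity, because $2r+1<2m$. By orthogonality, we find
\[
\pi_r(0)^2=2m\int_0^\infty\frac{\pi_r^2W}{1+t}\dd t,\qquad
2r+1=2m\int_0^\infty\frac{t\,\pi_r^2W}{1+t}\dd t .
\]
Adding these gives $\pi_r(0)^2=2m-2r-1$. Thus $K_{q,mQ,n}(0,0)=2mq-q^2$, and it remains to
divide by $qb=2mq$.
\end{proof}

The right-hand side tends to the universal value $\Lambda(0)/q=1$ if and only if
$q/m\to0$.

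\end{document}
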